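\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\HL}{M_{\mathrm{HL}}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Approximate Identities That Characterize\\ the Hardy Space $H^1(\mathbb R^n)$
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B30;
Secondary 42B25, 42B35.
\endgraf {\it Key words and phrases}. Hardy space, approximate identity, maximal
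function, rough kernel, BMO, Carleson measure.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad
Let $\vp\in L^1(\rn)$ have integral one, and let $H^1_\vp(\rn)$ consist of the
integrable functions $f$ for which $\sup_{t>0}|\vp_t*f|$ is integrable. We prove
that $H^1_\vp(\rn)=H^1(\rn)$ if and only if $H^1_\vp(\rn)$ contains the bounded
functions of mean zero supported in the unit ball. Thus the upper inequality of
Fefferman and Stein implies the lower one, with no assumption on the smoothness,
decay or sign of $\vp$. The same holds for the nontangential maximal function. As
applications, we obtain an exact Dini criterion for radially decreasing kernels and
Carleson's representation of $\BMO$ for rough kernels. We also show that
$H^1_\vp(\rn)\subset H^1(\rn)$ whenever $n=1$ or $\vp$ is radial, and that for each
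$n\ge2$ this inclusion fails for some real-analytic $\vp$.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

The \emph{Hardy space} $H^1=H^1(\rn)$ was introduced by Stein and Weiss \cite{sw}
through systems of conjugate harmonic functions. Write
$\vp_t:=t^{-n}\vp(\cdot/t)$. Fefferman and Stein \cite{fs} proved that, if $\vp$
is a Schwartz function with integral one, then
\begin{equation}\label{FS}
C^{-1}\|f\|_{H^1}\le\Big\|\sup_{t>0}|\vp_t*f|\Big\|_{1}\le C\|f\|_{H^1}
\end{equation}
for all $f\in L^1$, and likewise for the nontangential maximal function. They also
identified the dual of $H^1$ with the space $\BMO$ of John and Nirenberg \cite{jn}.
The dual form of \eqref{FS} is the representation of $\BMO$ functions by balayages
of Carleson measures; see Carleson \cite{c} and Uchiyama \cite{u1}.

Some hypothesis on $\vp$ is needed in \eqref{FS}. For the normalized characteristic
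function of a ball, only $f=0$ has an integrable maximal function. The upper
inequality belongs to Calder\'on--Zygmund theory and holds under the
H\"ormander-type condition of Z\'o \cite{z}. The usual proofs of the lower
inequality build test functions out of dilates of $\vp$, and they need a rate of
smoothness and of decay to sum the resulting series; see \cite{fs,u2,st}. The recent
preprint \cite{r26} gives sufficient conditions for the kernels of spectral
multipliers of the Laplacian. It allows singularities at the origin and polynomial
decay, which it handles by averaging dilates of the multiplier.

Weiss \cite{w} drew attention to the way in which the space defined by a maximal
function depends on its kernel. In answer to a question of his, Uchiyama and Wilson
\cite{uw} showed that, on the line, the nontangential space can differ from both
$\{0\}$ and $H^1$. This leaves two basic questions.
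\begin{enumerate}
\item[(Q1)] Exactly which kernels characterize $H^1$?
\item[(Q2)] Does an integrable maximal function always force $f\in H^1$?
\end{enumerate}
To the best of our knowledge, both have remained open, even for $n=1$. We answer
them for arbitrary integrable kernels, in the following setting.

\begin{defn}\label{d1}
For $\vp,f\in L^1(\rn)$, the \emph{radial} and \emph{nontangential maximal
functions} are
$$M_\vp f(x):=\sup_{t\in\mathbb Q,\,t>0}|\vp_t*f(x)|,\qquad
N_\vp f(x):=\sup_{t>0}\,\esssup_{|y-x|<t}|\vp_t*f(y)|.$$
We call $\vp$ an \emph{approximate identity} if $\int\vp=1$, and then put
$$H^1_\vp:=\{f\in L^1:\ M_\vp f\in L^1\},\qquad
\widetilde H^1_\vp:=\{f\in L^1:\ N_\vp f\in L^1\}.$$
Let $B_0:=B(0,1)$, and let $\cA$ be the set of functions $a$ that vanish outside
$B_0$ and satisfy $\|a\|_\infty\le1$ and $\int a=0$. For any $\vp\in L^1$, put
$$[\vp]:=\sup_{a\in\cA}\|M_\vp a\|_1\in[0,\infty].$$
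\end{defn}

\begin{rem}\label{r1}
(i) The map $t\mapsto\vp_t*f$ is continuous in $L^1$. Hence
$|\vp_t*f|\le M_\vp f$ almost everywhere for each real $t>0$, and $M_\vp$ commutes
with translations and dilations up to null sets. If $\vp$ or $f$ is bounded, then
$\vp_t*f(x)$ is continuous in $(x,t)$ and the supremum may be taken over all $t>0$.

(ii) Almost everywhere, $M_\vp f\le N_\vp f$ and
$M_\vp(k*f)\le|k|*M_\vp f$ for $k\in L^1$. Both maximal operators are countably
subadditive on series that converge absolutely in $L^1$. For an approximate
identity, $|f|\le M_\vp f$ almost everywhere, so $H^1_\vp$ is a Banach space with
norm $\|M_\vp f\|_1$.
\end{rem}

We now describe the results section by section.

In Section \ref{s2}, we show that every kernel with $[\vp]<\infty$ is a limit of
test functions in the norm $[\,\cdot\,]$; see Theorem \ref{dense}. The main point
is that the functions $M_\vp a$, $a\in\cA$, cannot lose mass at infinity. This
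follows from a random-sign argument and the John--Nirenberg inequality, which
allows bounded atoms to be replaced by $L^2$ atoms.

Section \ref{s3} answers (Q1). By Theorem \ref{main}, $H^1_\vp=H^1$ if and only if
$M_\vp a\in L^1$ for every $a\in\cA$, and similarly for $N_\vp$. In particular,
$H^1_\vp$ is never strictly larger than $H^1$. The difficulty is that Theorem
\ref{dense} gives no rate of approximation, so the error cannot be compared with
the constants in \eqref{FS} for the approximating kernels. We overcome this with a
good-$\lambda$ inequality in which the loss caused by the rough part of $\vp$ does
not depend on the smooth part.

Section \ref{s4} contains applications. Z\'o's condition is sufficient for both
halves of \eqref{FS}, but it is not necessary. For a radially decreasing kernel,
$H^1_\vp$ equals $H^1$ or $\{0\}$ according as an explicit Dini integral converges
or diverges. Carleson's representation holds whenever $[\vp]<\infty$.

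Section \ref{s5} answers (Q2). The answer is yes for $n=1$ and for radial kernels
(Theorem \ref{incl}), and it is no in every dimension $n\ge2$ (Theorem
\ref{counter}).

As for notation, $A\lesssim B$ means $A\le CB$, and $A\sim B$ means
$A\lesssim B\lesssim A$. Functions may be complex-valued, $\|\cdot\|_p$ is the
norm of $L^p$, and $\HL$ is the Hardy--Littlewood maximal operator. We write
$\widehat f(\xi):=\int f(x)e^{-ix\cdot\xi}\,dx$ and call $\supp\widehat f$ the
\emph{spectrum} of $f$.

\section{Tightness and Approximation by Test Functions}\label{s2}

In this section we prove that the upper inequality in \eqref{FS} alone forces
$\vp$ to be close to a test function.

Fix an integer $m$, sufficiently large in terms of $n$. The \emph{grand maximal
function} $\cM f(x)$ is the supremum of $|\int f\zeta|$ over all $r>0$ and all
$\zeta\in C_c^\infty(B(x,r))$ with
$\|\partial^\beta\zeta\|_\infty\le r^{-n-|\beta|}$ for $|\beta|\le m$. It is lower
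semicontinuous, and we take $\|f\|_{H^1}:=\|\cM f\|_1$. By the definition, if
$\zeta\in C_c^\infty(B(0,R))$, then
\begin{equation}\label{gm}
|\zeta_t*f(y)|\le C_R\|\zeta\|_{C^m}\cM f(x)\quad\text{whenever }|x-y|\le t.
\end{equation}

The following facts are classical; see \cite{cw} and \cite[Chapter III]{s}. Part
(ii) is the predual form of the John--Nirenberg inequality.

\begin{lem}\label{facts}
{\rm(i)} Every $f\in H^1$ can be written as
$f=\sum_j\lambda_j(a_j)_{r_j}(\cdot-x_j)$ with $a_j\in\cA$, $r_j>0$, $x_j\in\rn$
and $\sum_j|\lambda_j|\lesssim\|f\|_{H^1}$.

{\rm(ii)} If $a\in L^2$ vanishes outside $B_0$ and $\int a=0$, then
$\|a\|_{H^1}\lesssim\|a\|_2$.

{\rm(iii)} The Riesz transforms $R_1,\dots,R_n$ are bounded on $H^1$.
\end{lem}

\begin{lem}\label{test}
Let $\vp\in L^1$, and let $T$ be $M_\vp$ or $N_\vp$. If $Ta\in L^1$ for every
$a\in\cA$, then $A:=\sup_{a\in\cA}\|Ta\|_1$ is finite, and
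$\|Tf\|_1\le C_nA\|f\|_{H^1}$ for all $f\in H^1$.
\end{lem}

\begin{proof}
The set $\cA$ is the unit ball of a closed subspace of $L^\infty$. On this subspace
$a\mapsto\|Ta\|_1$ is a finite seminorm, and it is lower semicontinuous by Fatou's
lemma. Baire's theorem gives $A<\infty$. The estimate follows from Lemma
\ref{facts}(i) and Remark \ref{r1}.
\end{proof}

\begin{lem}\label{vector}
For $\vp\in L^1$ and $f\in H^1$, put $\cM^*_\vp f:=\sup_{s>0}\cM(\vp_s*f)$. Then
$$\|\cM^*_\vp f\|_1\le C_n[\vp]\,\|f\|_{H^1}.$$
\end{lem}

\begin{proof}
Fix $r\in(\frac{n-1}n,1)$. For $g\in H^1$, let $\mathcal Rg:=|g|+\sum_j|R_jg|$. We
first recall why
\begin{equation}\label{point}
(\cM g)^r\le C_n\HL\big(\HL((\mathcal Rg)^r)\big)\quad\text{everywhere}.
\end{equation}
Let $\mathcal P_t$ be the Poisson kernel, and let $g^*$ be the nontangential
maximal function of $\mathcal P_t*g$. The subharmonicity theorem of Stein and Weiss
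gives $|\mathcal P_t*g|^r\lesssim\mathcal P_t*(\mathcal Rg)^r$; see
\cite[III.4.2]{s}. Hence $(g^*)^r\lesssim\HL((\mathcal Rg)^r)$. By
\cite[III.1.7]{s}, there is a $\Phi\in\cS$ with integral one such that
$N_\Phi g\lesssim g^*$. By \cite[III.1.3--1.4]{s},
$$\cM g(x)\lesssim\sup_{y,t}|\Phi_t*g(y)|(1+|x-y|/t)^{-n/r}.$$
Since $|\Phi_t*g(y)|\le N_\Phi g$ on $B(y,t)$, the $r$th power of the right-hand
side is at most $C\HL((N_\Phi g)^r)(x)$. This proves \eqref{point}.

Now take $g=\vp_s*f$. Then $R_jg=\vp_s*R_jf$, so
$$\mathcal Rg\le M_\vp f+\sum_jM_\vp(R_jf)\quad\text{almost everywhere}.$$
The right-hand side does not depend on $s$. By Lemmas \ref{facts}(iii) and
\ref{test}, its integral is at most $C_n[\vp]\|f\|_{H^1}$. The lemma follows from
\eqref{point} and the boundedness of $\HL$ on $L^{1/r}$.
\end{proof}

The next lemma uses a type $2$ argument that is familiar from the work of Rosenthal
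\cite{ro} and Maurey \cite{ma} on operators with values in $L^1$.

\begin{lem}\label{tight}
If $[\vp]<\infty$, then
$$\tau(R):=\sup_{a\in\cA}\int_{|x|>R}M_\vp a(x)\,dx\to0\quad\text{as }R\to\infty.$$
\end{lem}

\begin{proof}
If not, there are $c>0$, functions $a_j\in\cA$ and pairwise disjoint annuli $D_j$
such that $\int_{D_j}M_\vp a_j\ge c$ for all $j$. Let
$a:=\sum_{j=1}^J\sigma_ja_j$, where the $\sigma_j$ are independent random signs.
Since $a_j=\mathbb E(\sigma_ja)$, sublinearity gives
$M_\vp a_j\le\mathbb E\,M_\vp a$ for $j\le J$. By Lemmas \ref{test} and
\ref{facts}(ii),
$$cJ\le\mathbb E\|M_\vp a\|_1\lesssim[\vp]\,\mathbb E\|a\|_2\lesssim[\vp]\sqrt J.$$
This is false for large $J$.
\end{proof}

Let $\mathbb G$ be the group of maps $g=sU$ with $s>0$ and $U\in SO(n)$, and let
$dg$ be its Haar measure. Put $\vp^g(x):=s^{-n}\vp(g^{-1}x)$. For a nonnegative
$k\in C_c^\infty(\mathbb G)$ with $\int k\,dg=1$, define
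$$A_k\vp:=\int_{\mathbb G}\vp^g\,k(g)\,dg.$$
Clearly $\int A_k\vp=\int\vp$.

\begin{lem}\label{aver}
For every $\vp\in L^1$, we have $[A_k\vp]\le C_k\|\vp\|_1$. If $\vp$ vanishes
outside a compact subset of $\rn\setminus\{0\}$, then $A_k\vp\in C_c^\infty$.
\end{lem}

\begin{proof}
The map $(g,\omega)\mapsto(g\omega,\omega)$ is a submersion of
$\mathbb G\times S^{n-1}$ into $(\rn\setminus\{0\})\times S^{n-1}$. Hence the image
of $k\,dg$ under $g\mapsto g\omega$ has a density $K^\omega(x)$ that is smooth in
$(x,\omega)$ and supported in a fixed annulus. Since
$\int hA_k\vp=\iint h(gy)\vp(y)k(g)\,dy\,dg$ for every test function $h$, we have
$$A_k\vp=\int_\rn\vp(y)\,\big(K^{y/|y|}\big)_{|y|}\,dy.$$
This gives the second assertion. Together with \eqref{gm}, it also gives
$M_{A_k\vp}a\le C_k\|\vp\|_1\cM a$ for $a\in\cA$, and hence the first.
\end{proof}

\begin{thm}\label{dense}
Let $\vp$ be an approximate identity with $[\vp]<\infty$. For every $\ep>0$, there
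is a $\theta\in C_c^\infty(\rn)$ such that $\int\theta=1$ and $[\vp-\theta]<\ep$.
\end{thm}

\begin{proof}
For $g=sU$ and $a\in\cA$, we have $M_{\vp^g}a(x)=M_\vp(a\circ U)(U^{-1}x)$ and
$a\circ U\in\cA$. Also, $M_{\vp-\vp^g}a\le\|\vp-\vp^g\|_1$ everywhere. Thus, for
every $R>0$,
$$[\vp-\vp^g]\le|B(0,R)|\,\|\vp-\vp^g\|_1+2\tau(R).$$
By Lemma \ref{tight}, $[\vp-\vp^g]\to0$ as $g$ tends to the identity. If $k$ is
supported close enough to the identity, Minkowski's inequality therefore gives
$[\vp-A_k\vp]<\ep/2$.

Fix such a $k$. Choose an approximate identity $\vp'$ that vanishes outside a
compact subset of $\rn\setminus\{0\}$ and satisfies $C_k\|\vp-\vp'\|_1<\ep/2$. By
Lemma \ref{aver}, $\theta:=A_k\vp'$ has the required properties.
\end{proof}

\section{The Kernels That Characterize $H^1(\rn)$}\label{s3}

In this section we prove the main theorem. Throughout the section,
$\phi\in C_c^\infty(B_0)$ is a fixed function with integral one. We need a standard
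estimate from the Calder\'on--Zygmund decomposition of a distribution; compare
\cite[III.2]{s}.

\begin{lem}\label{whit}
Let $\Omega\subset\rn$ be open, and let $g\in L^1$ satisfy $\cM g\le\alpha$ outside
$\Omega$. Then, for all $x\notin\Omega$ and $t>0$,
$$\left|\int_\Omega g(y)\,\phi\Big(\frac{x-y}t\Big)\,dy\right|
\le C\alpha\,|\Omega\cap B(x,2t)|,$$
where $C$ depends only on $n$ and $\phi$.
\end{lem}

\begin{proof}
Take a Whitney cover of $\Omega$ by balls $B_j=B(x_j,r_j)$ of bounded overlap, with
$4r_j=\operatorname{dist}(x_j,\rn\setminus\Omega)$. Take a partition of unity
$\sum_j\zeta_j=\chi_\Omega$ with $0\le\zeta_j\in C_c^\infty(B_j)$ and
$|\partial^\beta\zeta_j|\lesssim r_j^{-|\beta|}$.

If $B_j$ meets $B(x,t)$, then $4r_j\le|x_j-x|<t+r_j$. Hence $r_j<t/3$ and
$B_j\subset\Omega\cap B(x,2t)$. The function $\zeta_j\phi((x-\cdot)/t)$ is
supported in a ball of radius $5r_j$ centered outside $\Omega$, and its derivatives
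of order $l\le m$ are $O(r_j^{-l})$. Its integral against $g$ is therefore
$O(\alpha|B_j|)$. Summing over $j$ proves the lemma.
\end{proof}

\begin{thm}\label{main}
For any approximate identity $\vp\in L^1(\rn)$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $H^1_\vp=H^1$;
\item[\rm(ii)] $M_\vp a\in L^1$ for every $a\in\cA$;
\item[\rm(iii)] the integrals $\int_{B_0}|b-b_{B_0}|$ are uniformly bounded, where
$b_{B_0}$ is the mean of $b$ on $B_0$ and $b$ ranges over the finite sums
$$b(y)=\sum_j\int_\rn\vp_{t_j}(x-y)g_j(x)\,dx,\qquad t_j>0,\quad\sum_j|g_j|\le1;$$
\item[\rm(iv)] for every $\ep>0$, there is a $\theta\in C_c^\infty$ with
$\int\theta=1$ and $[\vp-\theta]<\ep$;
\item[\rm(v)] $\|M_\vp f\|_1\sim\|f\|_{H^1}$ for all $f\in L^1$, the value $\infty$
being allowed.
\end{enumerate}
Moreover, $\widetilde H^1_\vp=H^1$ if and only if $N_\vp a\in L^1$ for every
$a\in\cA$. In that case, $\|N_\vp f\|_1\sim\|f\|_{H^1}$ for all $f\in L^1$.
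\end{thm}

\begin{proof}
It is clear that (v) implies (i) and that (i) implies (ii). By Lemma \ref{test},
(ii) is equivalent to $[\vp]<\infty$. Hence (ii) implies (iv) by Theorem
\ref{dense}.

For $b$ as in (iii) and $a\in\cA$, we have
$\int ab=\sum_j\int g_j\,(\vp_{t_j}*a)$. The supremum of $|\int ab|$ over $b$ is
$\|M_\vp a\|_1$, while its supremum over $a$ is comparable to
$\int_{B_0}|b-b_{B_0}|$. So (iii) is also equivalent to $[\vp]<\infty$.

It remains to show that (iv) implies (v). Condition (iv) gives $[\vp]<\infty$, so
the upper inequality follows from Lemma \ref{test}. We prove the lower inequality
in three steps. In the first two we assume that $f\in H^1$, and the constants
$C,C_0,C_1,C_2$ depend only on $n$ and $\phi$.

\smallskip
\emph{Step 1: a local estimate.}
Let $\ep\in(0,1)$ be small, to be fixed in Step 2. Write $\vp=\theta+\psi$ with
$\theta$ as in (iv), so that $[\psi]<\ep$. Define
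$$G:=\cM f+\ep^{-1}\cM^*_\psi f.$$
This function is lower semicontinuous. By Lemma \ref{vector} and by \eqref{FS} for
$\phi$,
\begin{equation}\label{G}
\|G\|_1\le C_1\|f\|_{H^1},\qquad\|f\|_{H^1}\le C_0\|M_\phi f\|_1.
\end{equation}
Put $\gamma:=1/(2C_0C_1)$.

As $\delta\to0$, the functions $\phi*\theta_\delta$ converge to $\phi$ in $C^m$,
and their supports eventually lie in $B(0,2)$. By \eqref{gm}, we can fix
$\delta>0$, independently of $f$, such that
$|(\phi-\phi*\theta_\delta)_t*f|\le\ep\cM f$ for all $t>0$. Again by \eqref{gm},
$|\phi_t*\psi_{\delta t}*f|\le C\cM^*_\psi f$. Hence
\begin{equation}\label{close}
|\phi_t*f(x)-\phi_t*\vp_{\delta t}*f(x)|\le C\ep G(x)\quad\text{for all }x,t.
\end{equation}
By \eqref{gm}, there is also a constant $D$, depending on $\theta$ and $\delta$,
such that
\begin{equation}\label{smooth}
|\theta_{\delta t}*f(y)|\le D\,\cM f(x)\quad\text{for }y\in B(x,t).
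\end{equation}
Fix $K>\max\{1,1/\gamma,D/(\gamma\ep)\}$. For $\lambda>0$, let
$$E_\lambda:=\{\gamma G\le\lambda<M_\phi f\},\qquad
\Omega_\lambda:=\{G>K\lambda\}.$$

Let $x\in E_\lambda$, so that $x\notin\Omega_\lambda$. Choose $t$ with
$|\phi_t*f(x)|>\lambda$, and put $B:=B(x,t)$ and $\eta(y):=\phi((x-y)/t)$. By
\eqref{gm}, there is a $C_2\ge1$ such that $G>\lambda/C_2$ on $B$. If $\ep$ is
small in terms of $n$ and $\phi$, then \eqref{close} gives
$|\phi_t*\vp_{\delta t}*f(x)|\ge\lambda/2$. Therefore
$$\frac{\lambda t^n}2\le
\left|\int_{B\setminus\Omega_\lambda}(\vp_{\delta t}*f)\,\eta\right|
+\left|\int_{\Omega_\lambda}(\theta_{\delta t}*f)\,\eta\right|
+\left|\int_{\Omega_\lambda}(\psi_{\delta t}*f)\,\eta\right|
=:\mathrm I_1+\mathrm I_2+\mathrm I_3.$$
By Remark \ref{r1}(i), $\mathrm I_1\le C\int_{B\setminus\Omega_\lambda}M_\vp f$. By
\eqref{smooth} and the choice of $K$,
$$\mathrm I_2\le CD\gamma^{-1}\lambda|\Omega_\lambda\cap B|
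\le C\ep K\lambda|\Omega_\lambda\cap B|.$$
Outside $\Omega_\lambda$ we have $\cM(\psi_{\delta t}*f)\le\ep G\le\ep K\lambda$.
Lemma \ref{whit} thus gives
$\mathrm I_3\le C\ep K\lambda|\Omega_\lambda\cap B(x,2t)|$. Altogether,
\begin{equation}\label{local}
\lambda\le C\,\HL V_\lambda(x)\quad\text{for all }x\in E_\lambda,
\end{equation}
where
$$V_\lambda:=\chi_{\{\lambda/C_2<G\le K\lambda\}}M_\vp f
+\ep K\lambda\,\chi_{\Omega_\lambda}.$$

\emph{Step 2: integration in $\lambda$.}
By \eqref{local} and the weak type $(1,1)$ of $\HL$,
$$|E_\lambda|\le\frac C\lambda\int_{\{G/K\le\lambda<C_2G\}}M_\vp f
+C\ep K\,|\{G>K\lambda\}|.$$
Integrate over $\lambda\in(0,\infty)$. The factor $K$ in the last term cancels, and
we obtain
$$\int_\rn(M_\phi f-\gamma G)_+\le C\log(C_2K)\|M_\vp f\|_1+C\ep\|G\|_1.$$
By \eqref{G} and the choice of $\gamma$,
$$\frac1{2C_0}\|f\|_{H^1}\le C\log(C_2K)\|M_\vp f\|_1+CC_1\ep\|f\|_{H^1}.$$
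Now fix $\ep$ so small that also $CC_1\ep\le1/(4C_0)$. Since $K$ does not depend on
$f$, we conclude that $\|f\|_{H^1}\le C_\vp\|M_\vp f\|_1$ for all $f\in H^1$.

\smallskip
\emph{Step 3: general $f$.}
Let $f\in L^1$ and $f^j:=(\phi_{1/j}-\phi_j)*f$. Then $f^j\in H^1$, because
$\phi_{1/j}-\phi_j\in H^1$. By Step 2 and Remark \ref{r1}(ii),
$$\|\cM f^j\|_1\le2C_\vp\|\phi\|_1\|M_\vp f\|_1.$$
Since $f^j\to f$ as distributions, $\cM f\le\liminf_j\cM f^j$. Fatou's lemma gives
the lower inequality in (v).

\smallskip
Finally, suppose that $N_\vp a\in L^1$ for every $a\in\cA$. Then (ii) holds, so (v)
and Lemma \ref{test} give
$$\|f\|_{H^1}\lesssim\|M_\vp f\|_1\le\|N_\vp f\|_1\lesssim\|f\|_{H^1}$$
for all $f\in L^1$. The converse is immediate from $\cA\subset H^1$.
\end{proof}

\begin{rem}\label{r3}
(i) For Schwartz kernels, (v) is the theorem of Fefferman and Stein, which the
proof uses for $\phi$. For kernels with H\"older regularity and power decay, see
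\cite{u2,st}. For general $\vp\in L^1$, Theorem \ref{main} appears to be new.

(ii) Let $\vp=\int_0^\infty\Phi_s\,d\nu(s)$, where $\Phi\in\cS$ has integral one
and $\nu$ is any complex measure on $(0,\infty)$ of total integral one. Then
$[\vp]\le\|\nu\|[\Phi]<\infty$, so $H^1_\vp=H^1$. Take $\Phi$ to be a Gaussian. It
follows that $\sup_t|F(-t\Delta)f|$ characterizes $H^1$ for every completely
monotone $F$ with $F(0+)=1$ and $F(\infty)=0$, however slowly these limits are
approached. Compare \cite{r26}.
\end{rem}

\section{Explicit Criteria and the Carleson Representation of $\BMO(\rn)$}\label{s4}

In this section we give three applications of Theorem \ref{main}. The first
concerns an averaged form of the condition of Z\'o \cite{z}.

\begin{cor}\label{zo}
If an approximate identity $\vp$ satisfies
\begin{equation}\label{Z}
\int_{|y|<1}\int_{|x|>2}\sup_{t\in\mathbb Q,\,t>0}|\vp_t(x-y)-\vp_t(x)|\,dx\,dy<\infty,
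\end{equation}
then $H^1_\vp=H^1$.
\end{cor}

\begin{proof}
Let $a\in\cA$. Then $M_\vp a\le\|\vp\|_1$ everywhere. Since $\int a=0$, the
integral of $M_\vp a$ over $\{|x|>2\}$ is at most the left-hand side of \eqref{Z}.
Now apply Theorem \ref{main}.
\end{proof}

\begin{rem}\label{r4}
Condition \eqref{Z} is not necessary. Let $n=1$, and let $0\le\eta\in C_c^\infty$
equal $1$ on $[0,2\pi]$. Put
$$\vp(x):=c\,\eta(x)\Big[2+\sum_{j\ge1}j^{-2}\cos(2^jx)\Big],$$
where $c>0$ is chosen so that $\int\vp=1$. For $0<y<1$, $x>2$ and $t=x/(2\pi)$,
$$\vp_t(x)-\vp_t(x-y)=\frac{2\pi c}x\sum_{j\ge1}j^{-2}\big[1-\cos(2^{j+1}\pi y/x)\big].$$
For large $j$, the integral in $x$ of the $j$th term is comparable to $1/j$. So
\eqref{Z} fails.

On the other hand, let $e^j(x):=\eta(x)e^{\pm i2^jx}$ and $a\in\cA$. For $|x|>2$,
the function $(e^j)_t*a(x)$ vanishes unless $t\gtrsim|x|$, and
$$|(e^j)_t*a(x)|\lesssim t^{-1}|\widehat a(\pm2^j/t)|+t^{-2}.$$
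Hence $\|M_{e^j}a\|_1\lesssim1+\sum_{l\le j+C}\alpha_l$, where
$\alpha_l:=\sup_{2^{l-1}\le|\xi|\le2^l}|\widehat a(\xi)|$. Now
$\alpha_l\lesssim2^l$ for $l\le0$, and
$\sum_{l>0}\alpha_l^2\lesssim\|\widehat a\|_2^2+\|\widehat a\,'\|_2^2\lesssim1$.
Thus $[e^j]\lesssim\sqrt j$. It follows that $[\vp]<\infty$, and so $H^1_\vp=H^1$.
\end{rem}

For radially decreasing kernels, the criterion becomes completely explicit. The
passage in the proof from one nonzero element of $H^1_\vp$ to a fixed atom follows
an idea of Uchiyama and Wilson \cite{uw}.

\begin{thm}\label{dini}
Let $\vp(x)=h(|x|)$ be an approximate identity with $h$ nonincreasing on
$(0,\infty)$, and put
$$\omega(\delta):=\sup_{r>0}r^n\big[h(r)-h((1+\delta)r)\big].$$
If $\int_0^1\omega(\delta)\,\frac{d\delta}\delta<\infty$, then $H^1_\vp=H^1$.
Otherwise, $H^1_\vp=\{0\}$.
\end{thm}

\begin{proof}
Since $\vp$ is integrable, $h\ge0$ and $r^nh(r)\lesssim1$. So $\omega$ is bounded.
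For $|y|<1$ and $|x|>2$,
$$|\vp_t(x-y)-\vp_t(x)|\le(|x|-1)^{-n}\,\omega\Big(\frac2{|x|-1}\Big).$$
The first assertion therefore follows from Corollary \ref{zo}.

Conversely, suppose that $0\ne f\in H^1_\vp$. Choose $\sigma\in\cS$ with spectrum
in $\{1/2\le|\xi|\le2\}$ such that
$\sum_{j\in\mathbb Z}\widehat\sigma(2^j\xi)^2=1$ for $\xi\ne0$. The space $H^1_\vp$
is invariant under dilations and orthogonal maps. Hence it contains finitely many
functions $f_i$ whose Fourier transforms have no common zero in this annulus. By a
partition of unity and Wiener's lemma, $\sigma=\sum_ik_i*f_i$ with $k_i\in L^1$. So
$\sigma\in H^1_\vp$ by Remark \ref{r1}(ii).

Let $0\le\eta\in C_c^\infty(B_0)$ have integral one, and put
$a:=\eta-\eta(\cdot+6e_1)$. Then $a=\sum_j\sigma_{2^j}*\sigma_{2^j}*a$ and
$\|\sigma_{2^j}*a\|_1\lesssim2^{-|j|}$. Hence $M_\vp a\in L^1$.

If $x_1\ge|x|/2>0$, then $|x+6e_1|\ge|x|+3$, and so
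$$\vp_t*a(x)\ge t^{-n}\Big[h\Big(\frac{|x|+1}t\Big)-h\Big(\frac{|x|+2}t\Big)\Big].$$
Thus $M_\vp a(x)\ge(|x|+1)^{-n}\omega(1/(|x|+1))$ on this cone. Integrating over
the cone shows that the Dini integral converges.
\end{proof}

In the next theorem, $\vp_0*f:=f$. We consider weak$^*$ measurable families
$\nu=\{\nu_x\}_{x\in\rn}$ of complex measures on $[0,\infty)$, and put
$\|\nu\|:=\esssup_x|\nu_x|([0,\infty))$.

\begin{thm}\label{carl}
Let $\vp$ be an approximate identity with $[\vp]<\infty$. A locally integrable
function $b$ belongs to $\BMO$ if and only if there is a family $\nu$ with
$\|\nu\|<\infty$ such that
\begin{equation}\label{bal}
\int_\rn fb=\int_\rn\int_{[0,\infty)}\vp_t*f(x)\,d\nu_x(t)\,dx
\end{equation}
for all $f\in C_c(\rn)$ with $\int f=0$. Moreover,
$\|b\|_{\BMO}\sim\inf\|\nu\|$, where the infimum is over all such $\nu$.
\end{thm}

\begin{proof}
For $f$ as in the statement, $u_f(x)(t):=\vp_t*f(x)$ defines an element of
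$L^1(\rn;C_0[0,\infty))$. Its norm is $\|M_\vp f\|_1$, which is comparable to
$\|f\|_{H^1}$ by Theorem \ref{main}.

If $b\in\BMO$, then $u_f\mapsto\int fb$ has norm at most $C\|b\|_{\BMO}$, by
$H^1$--$\BMO$ duality. By the Hahn--Banach theorem, this functional extends to
$L^1(\rn;C_0[0,\infty))$. The dual of that space consists of the families $\nu$
with $\|\nu\|<\infty$, which gives \eqref{bal}.

Conversely, \eqref{bal} gives $|\int fb|\lesssim\|\nu\|\,\|f\|_{H^1}$. Testing on
continuous atoms yields $\|b\|_{\BMO}\lesssim\|\nu\|$.
\end{proof}

\begin{rem}
Formula \eqref{bal} says that, modulo constants, $b$ is the sum of the bounded
function $\nu_x(\{0\})$ and the $\vp$-balayage of the Carleson measure
$\chi_{\{t>0\}}\,d\nu_x(t)\,dx$. For regular kernels such as the Poisson kernel,
constructive proofs are given in \cite{c,u1}. By Theorem \ref{main}(iii), the
hypothesis $[\vp]<\infty$ is necessary for the estimate
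$\|b\|_{\BMO}\lesssim\|\nu\|$.
\end{rem}

\section{The Inclusion $H^1_\vp(\rn)\subset H^1(\rn)$}\label{s5}

In this section we study the lower inequality in \eqref{FS} when the upper one is
not assumed. The positive results come from applying Theorem \ref{main} to an
average of dilates of the kernel. Such averages were also used in \cite{fs,r26}.

\begin{thm}\label{incl}
Let $\vp\in L^1(\rn)$ be an approximate identity.

{\rm(i)} If $n=1$, or if $\vp$ is radial, then $\|f\|_{H^1}\lesssim\|M_\vp f\|_1$
for all $f\in L^1$. In particular,
$\widetilde H^1_\vp\subset H^1_\vp\subset H^1$.

{\rm(ii)} If $\int|\vp(x)|\log(e+|x|)\,dx<\infty$, then
$\|f\|_{H^1}\lesssim\|N_\vp f\|_1$ for all $f\in L^1$.
\end{thm}

\begin{proof}
(i) In both cases, $\vp^g=\vp_s$ for $g=sU\in\mathbb G$. Hence
$M_{A_k\vp}f\le M_\vp f$ almost everywhere. By Lemma \ref{aver},
$[A_k\vp]<\infty$, so Theorem \ref{main} applies to $A_k\vp$.

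(ii) Let $\phi$ be as in Section \ref{s3}, and put
$\Psi:=\int_1^2(\vp*\phi)_s\,ds$. Then $\int\Psi=1$ and
$M_\Psi f\le\|\phi\|_1N_\vp f$. It therefore suffices to prove $[\Psi]<\infty$.
Write
$$\Psi=\int_\rn\vp(y)\Psi^y\,dy,\qquad\Psi^y:=\int_1^2(\phi^y)_s\,ds,\qquad
\phi^y:=\phi(\cdot-y).$$
For $a\in\cA$, we have $M_{\Psi^y}a\le\|\phi\|_1$ and
$$M_{\Psi^y}a\le\sum_{j\in\mathbb Z}\int_1^4|(\phi^y)_{2^jv}*a|\,dv.$$
The function $(\phi^y)_t*a$ has $L^1$ norm $O(\min\{1,1/t\})$, uniformly in $y$. It
vanishes on $\{|x|>2\}$ when $t(1+|y|)\le1$. Thus
$[\Psi^y]\lesssim\log(e+|y|)$, and the moment condition gives $[\Psi]<\infty$.
\end{proof}

From now on, $n\ge2$. We write $x=(y,z)\in\R^{n-1}\times\R$ and
$\xi=(\xi',\xi_n)$. For $v\in\R^{n-1}$ and $\rho>0$, let
$$\Gamma(v,\rho):=\{\xi:\ |\xi'-\xi_nv|<\rho|\xi_n|\}.$$
Fix a real even $p\in\cS(\R)$ with spectrum in $[-1,1]$ and with $\widehat p=1$ on
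$[-1/2,1/2]$. Convolutions with dilates of a function of one variable will act in
the variable $z$.

Let $\chi\in C_c^\infty(\R^{n-1})$ be real, even and equal to $1$ on the unit ball.
Define $\Phi\in\cS(\rn)$ by $\widehat\Phi(\xi):=\chi(\xi')\widehat p(\xi_n)$. Then
$\int\Phi=1$, and $\Phi_t*f=p_t*f$ whenever the spectrum of $f$ lies in
$\Gamma(0,1)$.

\begin{lem}\label{block}
Let $\ep\in(0,1)$, $\alpha\in[0,1/2)$ and $|v|+\rho\le1$. There are real
$\psi,f\in\cS(\rn)$, with compact spectra contained in $\Gamma(v,\rho)$, such that
$\widehat\psi$ vanishes for $|\xi_n|\ge1$ and
$$\int_\rn|\psi(x)|\log^\alpha(e+|x|)\,dx<\ep,\qquad
\|M_{\Phi+\psi}f\|_1<11\ep\,\|M_\Phi f\|_1.$$
\end{lem}

\begin{proof}
We first work on $\R^{n-1}\times\T$, where $\T:=\R/2\pi\mathbb Z$ carries
normalized measure. The norm of $L^1(\R^{n-1}\times\T)$ is denoted by $\|\cdot\|$.

\smallskip
\emph{Step 1: the ingredients.}
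Choose a real trigonometric polynomial $u$ of mean zero, say of degree $d$, such
that
$$\|M_pu\|_{L^1(\T)}=1,\qquad\|u\|_{L^1(\T)}<\ep.$$
A multiple of a Fej\'er kernel of high order, minus its mean, will do. Indeed, the
maximal function of a point mass is not integrable, and Fatou's lemma applies.

For $L>0$, put $P:=L^{-1}\int_1^{e^L}p_s\,\frac{ds}s$. We have $p_s*u=u$ for
$s\le1/(2d)$, and $p_s*u=0$ for $s\ge1$. Hence
$$M_Pu\le|u|+L^{-1}\|p\|_1\|u\|_\infty\log(2d).$$
Fix $L$ so that $\|M_Pu\|_{L^1(\T)}<2\ep$.

The spectrum of $q:=p-P$ lies in $\{e^{-L}/2\le|\xi_n|\le1\}$. So there is a $T>1$
such that $q_\tau*u=0$ unless $\tau\in[1/T,T]$. Put $D:=1+\|q\|_1\|u\|_\infty$.

Take $0\le k\in\cS(\R^{n-1})$ with integral one and spectrum in the unit ball, and
put $\kappa:=(L')^{-1}\int_1^{e^{L'}}k_s\,\frac{ds}s$. For $\tau\in[1/T,T]$,
$$|\kappa_\tau-\kappa|\le\frac1{L'}
\bigg(\int_{1/T}^T+\int_{e^{L'}/T}^{e^{L'}T}\bigg)k_s\,\frac{ds}s,$$
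and the right-hand side has integral $4(\log T)/L'$. Fix $L'$ so large that
\begin{equation}\label{slow}
\Big\|\sup_{1/T\le\tau\le T}|\kappa_\tau-\kappa|\Big\|_1<\frac\ep D,
\quad\text{and hence}\quad
\Big\|\sup_{1/T\le\tau\le T}\kappa_\tau\Big\|_1\le2.
\end{equation}
Finally, fix an integer $\Lambda>d$ such that the integral of $\kappa$ over
$\{\Lambda^{-1/2}\le|y|<\Lambda^{1/2}\}$ is at least $3/4$.

\smallskip
\emph{Step 2: the example on the cylinder.}
Fix $\mu\in(\alpha,1/2)$. Let $K$ be an integer so large that
$\beta:=K^{-\mu}\le\ep/D$. For $1\le j\le K$, put $u^j(z):=u(\Lambda^jz)$ and
$\kappa^j:=\kappa_{\Lambda^{-j}}$.

Let $\eta\in\cS(\R^{n-1})$ be real, with spectrum in $B(0,2T\Lambda^K)$ and with
$\widehat\eta=1$ on $B(0,T\Lambda^K)$. We take $\eta$ to be a dilate of a fixed
function, so that $\|\eta\|_1\le C_n$. Define
$$\Psi:=\beta\,\kappa\otimes q,\qquad S:=\eta\otimes\sum_{j=1}^Ku^j,\qquad
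H:=-\beta\sum_{j=1}^K\kappa^j\otimes u^j,\qquad F:=S+H,$$
and write $W_tF:=p_t*F+\Psi_t*F$.

If $q_t*u^j\ne0$, then $\Lambda^jt\in[1/T,T]$, and therefore
$\kappa_t*\eta=\kappa_t$. Using $p=P+q$, we obtain
\begin{equation}\label{cancel}
W_tF=p_t*S+P_t*H
+\beta\sum_{j=1}^K\big(\kappa_t-\kappa^j-\beta\,\kappa_t*\kappa^j\big)\otimes(q_t*u^j).
\end{equation}
The functions $u^j$ are orthogonal and $M_p$ is bounded on $L^2(\T)$. Hence
$$\Big\|\sup_t|p_t*S|\Big\|\le C\sqrt K\,\|u\|_2=o(\beta K)
\quad\text{as }K\to\infty.$$
By the choice of $L$, $\|\sup_t|P_t*H|\|\le2\ep\beta K$. By \eqref{slow}, the
supremum over $t$ of the last term in \eqref{cancel} has norm at most
$\beta KD(\ep/D+2\beta)\le3\ep\beta K$. Therefore
\begin{equation}\label{up}
\Big\|\sup_t|W_tF|\Big\|\le(5\ep+o(1))\beta K.
\end{equation}

The annuli $Y_j:=\{\Lambda^{-j-1/2}\le|y|<\Lambda^{-j+1/2}\}$ are disjoint, and
$\int_{Y_j}\kappa^j\ge3/4$. On $Y_j\times\T$, we use the bound
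$$\sup_t|p_t*H|\ge\beta\kappa^j\otimes M_pu^j-\beta\sum_{i\ne j}\kappa^i\otimes M_pu^i.$$
Integrating and summing over $j$ gives $\|\sup_t|p_t*H|\|\ge\beta K(3/4-1/4)$. Hence
\begin{equation}\label{low}
\Big\|\sup_t|p_t*F|\Big\|\ge(1/2-o(1))\beta K.
\end{equation}
By \eqref{up} and \eqref{low}, for all large $K$,
\begin{equation}\label{ratio}
\Big\|\sup_t|W_tF|\Big\|<11\ep\,\Big\|\sup_t|p_t*F|\Big\|.
\end{equation}

\emph{Step 3: transfer to $\rn$.}
Take a real nonzero $w\in\cS(\R)$ with spectrum in $[-1,1]$. For $0<\delta<1$, put
$F^\delta(y,z):=F(y,z)w(\delta z)$. This is a Schwartz function, and its spectrum
is a compact subset of $\{|\xi'|\le2T\Lambda^K,\ |\xi_n|\ge1\}$.

For $t\ge1$, both $W_tF$ and $W_tF^\delta$ vanish. For $t\le1$, the mean value
theorem and the rapid decay of $p,q,\kappa,\eta$ and $w$ give
$$|W_tF^\delta(y,z)-w(\delta z)W_tF(y,z)|
\le C'\delta(1+\delta|z|)^{-2}(1+|y|)^{-n},$$
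where $C'$ does not depend on $t$ or $\delta$. The integral of this bound over
$\rn$ is independent of $\delta$. By periodicity in $z$, it follows that
$$\lim_{\delta\to0}\delta\,\Big\|\sup_t|W_tF^\delta|\Big\|_{L^1(\rn)}
=\|w\|_1\Big\|\sup_t|W_tF|\Big\|.$$
The same holds with convolution by $p_t$ in place of $W_t$. So, for small $\delta$,
\eqref{ratio} holds for $F^\delta$ with norms in $L^1(\rn)$.

Let $R:=3(T\Lambda^K+e^L)/\rho$, and define
$$\mathcal Lg(y,z):=R^{1-n}g(y/R,\,z+v\cdot y),\quad\text{so that}\quad
\widehat{\mathcal Lg}(\xi)=\widehat g\big(R(\xi'-\xi_nv),\xi_n\big).$$
The map $\mathcal L$ preserves $L^1$ norms and convolution products. It commutes
with dilations and with convolution in $z$. Put $f:=\mathcal LF^\delta$ and
$\psi:=\mathcal L\Psi$. By the choice of $R$, their spectra lie in
$\Gamma(v,\rho)\subset\Gamma(0,1)$. Hence
$$\Phi_t*f=\mathcal L(p_t*F^\delta),\qquad
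(\Phi+\psi)_t*f=\mathcal L(W_tF^\delta),$$
which proves the second inequality of the lemma.

Finally, $\log R=O(K)$ as $K\to\infty$, and $\kappa$ and $q$ do not depend on $K$.
Thus
$$\int_\rn|\psi(x)|\log^\alpha(e+|x|)\,dx
\le\beta\int_\rn|(\kappa\otimes q)(x)|\log^\alpha(e+3R|x|)\,dx=O(K^{\alpha-\mu}).$$
This is less than $\ep$ if $K$ was chosen large enough.
\end{proof}

\begin{thm}\label{counter}
For every $n\ge2$, there is a real-valued approximate identity
$\vp\in L^1(\rn)\cap L^\infty(\rn)$ with compact spectrum such that
$$\int_\rn|\vp(x)|\log^\alpha(e+|x|)\,dx<\infty\quad\text{for all }\alpha\in[0,1/2)$$
and
$$\widetilde H^1_\vp=H^1_\vp\not\subset H^1.$$
\end{thm}

\begin{proof}
Choose pairwise disjoint balls $B(v_j,\rho_j)$ in the unit ball of $\R^{n-1}$. Then
the cones $\Gamma(v_j,\rho_j)$ are pairwise disjoint. Apply Lemma \ref{block} in
the $j$th cone, with $\ep=2^{-j}$ and $\alpha=\alpha_j$, where
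$\alpha_j\uparrow1/2$. This gives functions $\psi^j$ and $f^j$. Put
$$\vp:=\Phi+\sum_{j\ge1}\psi^j.$$
The series converges in $L^1$, and $\vp$ has the stated moments. Each $\psi^j$ has
integral zero and spectrum in $B(0,2)$. So $\vp$ is an approximate identity with
compact spectrum. In particular, it is bounded and real-analytic.

Since the cones are disjoint, $\vp_t*f^j=(\Phi+\psi^j)_t*f^j$ for all $t$. By Lemma
\ref{block} and \eqref{FS} for $\Phi$,
$$\|M_\vp f^j\|_1\lesssim2^{-j}\|f^j\|_{H^1},\qquad f^j\ne0.$$
If $H^1_\vp$ were contained in $H^1$, the closed graph theorem would give
$\|f\|_{H^1}\lesssim\|M_\vp f\|_1$, because both Banach spaces embed continuously
in $L^1$. This is a contradiction, so $H^1_\vp\not\subset H^1$.

For $f\in L^1$, the function $\vp_t*f$ is bounded and has spectrum in $B(0,C/t)$.
Peetre's inequality \cite{p} therefore gives
$$\sup_{|x'-x|<t}|\vp_t*f(x')|\lesssim\big[\HL(|\vp_t*f|^{1/2})(x)\big]^2.$$
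Hence $N_\vp f\lesssim[\HL((M_\vp f)^{1/2})]^2$. Since $\HL$ is bounded on $L^2$,
we obtain $\widetilde H^1_\vp=H^1_\vp$.
\end{proof}

\begin{rem}\label{r5}
(i) By Theorem \ref{main}, the kernel in Theorem \ref{counter} also satisfies
$H^1\not\subset H^1_\vp$. So the two spaces can be incomparable when $n\ge2$. On
the line this cannot happen, and every space studied in \cite{uw} is a subspace of
$H^1(\R)$.

(ii) For $n\ge2$, a finite logarithmic moment of order $1$ forces
$\widetilde H^1_\vp\subset H^1$, while finite moments of all orders below $1/2$ do
not. We do not know what happens for orders in $[1/2,1)$.
\end{rem}

\end{document}
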